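\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\Ord}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}

\title{Fourier transforms on compact Lie groups are computable in quasi-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
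\maketitle

\begin{abstract}
We show that every compact Lie group has a fast Fourier transform. For a fixed group, the $d$ Fourier coefficients of a band-limited function can be computed exactly from $\Ord(d)$ samples in $\Ord(d\log^3 d)$ arithmetic operations, and the samples can be recovered at the same cost. For $U(n)$, $SU(n)$, $SO(n)$ and $\mathrm{Spin}(n)$ the bound improves to $\Ord(d\log^2 d)$ and holds in the orthonormal Gelfand--Tsetlin bases. Earlier algorithms for these families lose a power of the band limit that grows with the rank. We label the matrix coefficients by the joint spectrum of commuting operators, and prove that those whose labels lie in a cube are combinations of boundedly many functions, with rational coefficients whose degree is proportional to the side of the cube. The same argument gives fast transforms for the orthogonal polynomials attached to root systems. The implied constants are large, and we make no claim of numerical stability.
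\end{abstract}

\section{Introduction}

Let $G$ be a compact Lie group of dimension $D\ge1$ with identity component $G_0$, and measure weights using an $\mathrm{Ad}(G)$-invariant inner product. Given a \emph{band limit} $b\ge2$, let $\widehat G_b$ contain one matrix representation $\rho$, of dimension $d_\rho$, from each class of irreducible representations whose weights all have norm at most $b$. The entries of these representations span the space $\A_b$ of \emph{band-limited functions}. By Weyl's dimension formula,
$$
d:=\dim\A_b=\sum_{\rho\in\widehat G_b}d_\rho^2=\Theta(b^D).
$$
Every $f\in\A_b$ has the expansion
\begin{equation}\label{eq:expansion}
f(g)=\sum_{\rho\in\widehat G_b}d_\rho\tr\bigl(\hat f(\rho)\rho(g)\bigr),\qquad \hat f(\rho)=\int_G f(g)\rho(g^{-1})\,dg,
\end{equation}
and is determined by its values on a grid $\GG_b$ of $\Ord(d)$ points that are equispaced in Euler angles (Section~\ref{sec:poly}). We are concerned with the two directions of the Fourier transform:

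\begin{problem}\label{prob:synth}
Given the matrices $\hat f(\rho)$ for $\rho\in\widehat G_b$, compute the values of $f$ on $\GG_b$.
\end{problem}

\begin{problem}\label{prob:anal}
Given the values of $f\in\A_b$ on $\GG_b$, compute the matrices $\hat f(\rho)$.
\end{problem}

Direct summation takes $\Ord(d^2)$ operations. We will prove that for every compact Lie group both problems can be solved in $\Ord(d\log^3d)$ operations (Theorem~\ref{thm:main}), which is within logarithmic factors of the size of the input. For the unitary and orthogonal families, $\Ord(d\log^2d)$ operations suffice in the orthonormal Gelfand--Tsetlin bases (Corollary~\ref{cor:GZ}).

\bigskip

When $G$ is a torus these problems are solved by the classical FFT \cite{CT}. Driscoll and Healy \cite{DH} found an exact $\Ord(d\log^2d)$ algorithm for the two-sphere, and the same bound holds for $SO(3)$ and $SU(2)$; see \cite{KR}, and \cite{DU,HW} for recent work on these two groups. In rank one, ordinary FFTs take care of all but one of the angles, and what remains is a transform for orthogonal polynomials in a single variable.

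The closest prior work in higher rank is that of Maslen, who developed a sampling theory for compact groups \cite{MaslenSampling} and extended the method of separation of variables to the classical groups \cite{Maslen}; see also the surveys \cite{MR97,MR03}. His algorithms factor a group element and apply the factors one at a time in a Gelfand--Tsetlin basis. The factors are block diagonal, but the blocks grow with $b$. As a result the operation count exceeds $d$ by a power of $b$ that increases with the rank: for $U(n)$ it is $\Ord(b^{D+3n-3})$. To our knowledge it has remained open whether these powers can be replaced by logarithms for any simple group of rank at least two, including $SU(3)$.

Fast transforms for univariate orthogonal polynomials \cite{DHR,PST,BSS}, and more generally for matrices of small recurrence width \cite{DeSa}, work by divide and conquer. A recurrence expresses $m$ consecutive polynomials through boundedly many of them, with coefficients of degree $\Ord(m)$. We use the same outline. The difficulty with $D$ indices is that running a recurrence across a cube of side $m$ starts from a whole face, that is, from about $m^{D-1}$ functions. Butterfly algorithms \cite{CDY,BPO} have a related hierarchical structure and do apply in several dimensions, but they are approximate, and their cost depends on bounds for numerical ranks.

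We share the use of a joint spectrum with Olver's algorithm for decomposing representations of the symmetric group \cite{Olver}. It treats decomposition as a joint spectral problem for the commuting generators of the Gelfand--Tsetlin (GZ) algebra, and exploits the fact that the spectrum is known in advance to consist of lattice points. The Fourier transform decomposes the representation $\A_b$, and here the corresponding lattice has rank exactly $D$. Instead of diagonalising dense matrices, we subdivide the spectrum into cubes. A dimension count (Lemma~\ref{lem:cover}) then supplies boundedly many generating functions for each cube, without our ever writing down a recurrence. For groups that lack a suitable chain of subgroups, the commuting operators are the Euler operators $z_j\,\partial/\partial z_j$ acting on a generating series.

\begin{remark}
We use the customary model for Fourier transforms on groups \cite{BCS,MR97}. An operation is an addition or subtraction of complex numbers, or a multiplication by a precomputed constant that does not depend on $f$. We may choose a basis for each irreducible representation. Our choice is explicit and independent of $b$, but in Theorem~\ref{thm:main} it is not orthonormal in general. Implied constants depend on $G$ and on choices made once for $G$, and never on $b$.
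\end{remark}

We will use $G=SU(3)$ as a running example. Here $D=8$, the representation with highest weight $p\omega_1+q\omega_2$ has dimension $(p+1)(q+1)(p+q+2)/2$, and $d=\Theta(b^8)$. A Gelfand--Tsetlin basis vector is specified by three further integers, so a matrix entry carries $2+3+3=8$ labels, one for each Euler angle. Multiplication by an entry $g_{ij}$ of $g\in SU(3)$ changes each label by a bounded amount. These two facts are enough to bring the cost down from $\Ord(b^{16})$ to $\Ord(b^8\log^2b)$.

\bigskip

The remaining sections have the following contents.

\noindent Section~\ref{sec:irreps}: We recall Gelfand--Tsetlin bases, and bases of standard monomials for an arbitrary connected group.

\noindent Section~\ref{sec:poly}: We define the grid and reduce both problems to expanding a sum of Laurent polynomials in monomials.

\noindent Section~\ref{sec:growth}: We use commuting operators to show that the Laurent polynomials in question have \emph{bounded growth}.

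\noindent Section~\ref{sec:sum}: We prove that any family of bounded growth can be summed quickly, which settles the unitary and orthogonal groups.

\noindent Section~\ref{sec:general}: We invert the triangular change of basis that arises for a general group, and deal with disconnected groups.

\noindent Section~\ref{sec:alg}: We collect the steps into algorithms and describe the precomputation.

\noindent Section~\ref{sec:examples}: We give applications to invariant operators and to multivariate orthogonal polynomials.

\noindent Section~\ref{sec:future}: We list some questions that remain.

\section{Irreducible representations of compact Lie groups}\label{sec:irreps}

In this section $G$ is connected, with rank $r$ and $\nu$ positive roots, so that $D=r+2\nu$. We write $V_\lambda$ for the irreducible representation with highest weight $\lambda$, $d_\lambda$ for its dimension and $v_\lambda$ for a highest weight vector. We use two standard facts \cite[Chapters V and IX]{Knapp}. The weights of $V_\lambda$ have norm at most $\|\lambda\|$, and the highest weight of any constituent of $E\otimes V_\lambda$ is $\lambda$ plus a weight of $E$.

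\begin{definition}
We call $U(n)$, $SU(n)$, $SO(n)$ and $\mathrm{Spin}(n)$ the \emph{GZ groups}. Each comes with a chain $G=H_0\supset H_1\supset\cdots\supset H_p$. For $U(n)$ and $SU(n)$ the subgroups are $U(n-1),\ldots,U(1)$. For $SO(n)$ they are $SO(n-1),\ldots,SO(2)$, and for $\mathrm{Spin}(n)$ they are the double covers of these.
\end{definition}

Each restriction along the chain is multiplicity free \cite[Chapter IX]{Knapp} and $H_p$ is abelian. Hence $V_\lambda$ has an orthonormal \emph{Gelfand--Tsetlin basis}, indexed by \emph{patterns} $P=(P_0,\ldots,P_p)$ with $P_0=\lambda$. The vector indexed by $P$ lies in the $H_k$-isotypic component of highest weight $P_k$ for every $k$. We denote the matrix entries in this basis by $\rho_{PQ}(g)$, where $P_0=Q_0$. In every case
\begin{equation}\label{eq:count}
\rank G+2\sum_{k=1}^p\rank H_k=D.
\end{equation}
Indeed, the left side is $n+n(n-1)$ for $U(n)$ and one less for $SU(n)$. For the orthogonal groups it equals $1$ when $n=2$, and increases by $\lfloor n/2\rfloor+\lfloor (n-1)/2\rfloor=n-1$ in passing from $n-1$ to $n$. After choosing bases of the weight lattices we can therefore regard a pair $(P,Q)$ as a point of $\Z^D$.

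For an arbitrary connected group we realise the dual of $V_\lambda$ as the space of functions
$$
\RR_\lambda=\{g\mapsto\varphi(gv_\lambda):\varphi\in V_\lambda^*\},
$$
which extend to the complexification of $G$. Since $v_\lambda\otimes v_\mu$ generates a copy of $V_{\lambda+\mu}$, we have $\RR_\lambda\RR_\mu\subset\RR_{\lambda+\mu}$. Fix a reduced word $(i_1,\ldots,i_\nu)$ for the longest element of the Weyl group, let $Y_i$ be the lowering operator of the $i$th simple root, and put
$$
N(y)=\exp(y_1Y_{i_1})\cdots\exp(y_\nu Y_{i_\nu}).
$$
For $u\in\RR_\lambda$ the function $\tilde u(y):=u(N(y))$ is a polynomial of degree $\Ord(\|\lambda\|)$. Its \emph{leading exponent} is the lexicographically largest $a\in\N^\nu$ such that $y^a$ occurs in it, and we call $(\lambda,a)$ the \emph{label} of $u$. Labels add when functions are multiplied. Let $\Gamma$ be the monoid of all labels, and let $S_\lambda=\{a:(\lambda,a)\in\Gamma\}$.

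\begin{proposition}[\cite{Littelmann,BZ,Kaveh}]\label{prop:string}
Each $S_\lambda$ has $d_\lambda$ elements, and $\Gamma$ is the set of lattice points of a rational polyhedral cone. In particular, $\Gamma$ is finitely generated.
\end{proposition}

In more detail, Kaveh \cite[Theorem 1]{Kaveh} identifies the leading exponents of the dual canonical basis of $\RR_\lambda$ with its string parameters. These are distinct, so they make up all of $S_\lambda$. The description of the string parameters by a cone is due to Littelmann and to Berenstein and Zelevinsky; see \cite[Section 1]{AB} for the statement for all connected reductive groups.

Choose functions $u_1,\ldots,u_K$ whose labels $\ell_1,\ldots,\ell_K$ generate $\Gamma$, scaled so that each $\tilde u_j$ has leading coefficient one. For $e\in\N^K$ write $u^e=u_1^{e_1}\cdots u_K^{e_K}$.

\begin{definition}\label{def:standard}
For $(\lambda,a)\in\Gamma$, let $e(\lambda,a)$ be the lexicographically least $e\in\N^K$ with $\sum_j e_j\ell_j=(\lambda,a)$. We call $e(\lambda,a)$ a \emph{standard exponent} and $u_{\lambda,a}:=u^{e(\lambda,a)}$ a \emph{standard monomial}. The $u_{\lambda,a}$ with $a\in S_\lambda$ have distinct leading exponents, so they form a basis of $\RR_\lambda$. We define matrices $\rho_\lambda(g)$ by
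\begin{equation}\label{eq:rho}
u_{\lambda,a}(gh)=\sum_{c\in S_\lambda}\rho_\lambda(g)_{ac}\,u_{\lambda,c}(h).
\end{equation}
\end{definition}

Thus $\rho_\lambda(g)$ is the matrix of $g$ on $V_\lambda$ in the basis dual to the standard monomials. The next lemma is an instance of a Stanley decomposition \cite{SW}.

\begin{lemma}\label{lem:pieces}
The standard exponents form a finite disjoint union of \emph{pieces} $e^0+\N^I$, where $I\subset\{1,\ldots,K\}$ has at most $r+\nu$ elements and $\N^I$ denotes the vectors supported on $I$. We have $\|e(\lambda,a)\|=\Ord(1+\|\lambda\|)$. If $e(\lambda,a)$ and $e(\lambda,a')$ lie in the same piece, then their distance is $\Ord(\|a-a'\|)$.
\end{lemma}

\begin{proof}
The lexicographic order is compatible with addition, so a non-standard exponent stays non-standard when its entries are increased. By Dickson's lemma there are finitely many minimal non-standard exponents. If $M$ bounds their entries, then whether $e$ is standard depends only on the numbers $\min(e_j,M)$. Fixing these numbers gives the pieces.

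Distinct elements of a piece have distinct labels. An integer relation among the $\ell_j$ with $j\in I$, split into its positive and negative parts, would contradict this. So these $\ell_j$ are linearly independent. It follows that $|I|\le r+\nu$, and that on each piece the exponent is the restriction of a fixed affine function of the label. Both estimates follow, using $\|a\|=\Ord(\|\lambda\|)$.
\end{proof}

For $SU(3)$ and the word $(1,2,1)$, let $u_1,u_2,u_3$ be the entries of the first column of $g$, and let $u_4,u_5,u_6$ be the minors of its first two columns in rows $12$, $13$ and $23$. Then
$$
(\tilde u_1,\ldots,\tilde u_6)=(1,\ y_1+y_3,\ y_2y_3,\ 1,\ y_2,\ y_1y_2).
$$
The only relation among the labels is $\ell_1+\ell_6=\ell_2+\ell_5$, and the standard monomials are those not divisible by $u_1u_6$. There are $\binom{p+2}2\binom{q+2}2-\binom{p+1}2\binom{q+1}2$ of them in weight $p\omega_1+q\omega_2$, which is the dimension of that representation.

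\section{From harmonic analysis to polynomial arithmetic}\label{sec:poly}

We return to an arbitrary compact Lie group. Let $\T$ be the unit circle. The \emph{degree} of a Laurent polynomial will mean the largest absolute value of the exponent of any single variable.

\begin{definition}
An \emph{Euler parametrisation} is a map $\Phi:\T^D\to G$ of the form
$$
\Phi(x)=\kappa_1(x_1)\cdots\kappa_D(x_D)\,\gamma,
$$
with homomorphisms $\kappa_i:\T\to G$ and $\gamma\in G$, whose differential is invertible at some point.
\end{definition}

The usual Euler angles are an example. Such maps always exist: every element of the Lie algebra is tangent to a torus, so the derivatives of homomorphisms $\T\to G$ span the Lie algebra, and we may take $D$ independent ones.

In a representation from $\widehat G_b$, the eigenvalues of $\kappa_i(x_i)$ are powers $x_i^k$ with $|k|\le cb$ for a constant $c$. Hence $f\circ\Phi$ is a Laurent polynomial of degree at most $cb$ for every $f\in\A_b$. Choose one Euler parametrisation for each component of $G$, and let $M$ be the least power of two exceeding $4cb$. The grid $\GG_b$ is the list of points $\Phi(x)$, where $\Phi$ is one of the chosen maps and $x_1,\ldots,x_D$ are $M$th roots of unity. It has $\Ord(d)$ entries.

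We need the \emph{transposition principle} \cite[Chapter 13]{BCS}: if an $m\times n$ matrix can be applied to a vector in $L$ operations, then its transpose can be applied in $\Ord(L+m+n)$ operations. The following reduction is familiar for $SO(3)$; see for instance \cite{HW}.

\begin{proposition}\label{prop:reduce}
Suppose that for every Euler parametrisation $\Phi$, the monomial coefficients of
\begin{equation}\label{eq:laurent}
\sum_{\rho\in\widehat G_b}\tr\bigl(C_\rho\,\rho(\Phi(x))\bigr)
\end{equation}
can be computed from the matrices $C_\rho$ in $\Ord(d\log^kd)$ operations, where $k\ge1$. Then Problems~\ref{prob:synth} and~\ref{prob:anal} can be solved in $\Ord(d\log^kd)$ operations.
\end{proposition}

\begin{proof}
For Problem~\ref{prob:synth}, take $C_\rho=d_\rho\hat f(\rho)$ and finish with one $D$-dimensional FFT for each component of $G$.

For Problem~\ref{prob:anal}, suppose first that $h\in\A_{2b}$ vanishes on $\GG_b$. Each $h\circ\Phi$ has degree less than $M/2$ and is therefore zero. So $h$ vanishes on an open subset of every component, and $h=0$ by analyticity. Every linear functional on $\A_{2b}$ is thus a combination of evaluations on $\GG_b$. In particular there are weights $w_g$ with $\int_Gh=\sum_{g\in\GG_b}w_gh(g)$ for all $h\in\A_{2b}$. The entries of $f(g)\rho(g^{-1})$ lie in $\A_{2b}$, so
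$$
\hat f(\rho)=\sum_{g\in\GG_b}w_gf(g)\rho(g^{-1}).
$$
Apart from the weights, this is the transpose of the map sending $(C_\rho)$ to the values $\sum_\rho\tr(C_\rho\rho(g^{-1}))$ for $g\in\GG_b$. The hypothesis applies to that map, because $x\mapsto\Phi(x)^{-1}$ is again an Euler parametrisation. It is built from the homomorphisms $\gamma^{-1}\kappa_i(\cdot)^{-1}\gamma$, with the variables in reverse order.
\end{proof}

\section{Counting dimensions via commuting operators}\label{sec:growth}

The sum \eqref{eq:laurent} has $\Theta(b^D)$ terms, each of which may contain $\Theta(b^D)$ monomials. We now isolate the property that lets us avoid multiplying these two numbers.

Let $\Pi_m$ be the space of polynomials in $x_1,\ldots,x_D$ of degree at most $m$ in each variable. The product of two spaces of functions means the span of the products of their elements. A \emph{cube of side $m$} is a translate of $\{0,\ldots,m-1\}^D$ in $\Z^D$.

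\begin{definition}
A family $(F_s)_{s\in\Z^D}$ of Laurent polynomials in $x_1,\ldots,x_D$ has \emph{bounded growth} if there is an integer $R\ge1$ such that
$$
\dim(\Pi_mE_B)\le R(m+1)^D,\qquad\text{where } E_B:=\spn\{F_s:s\in B\},
$$
for every $m\ge1$ and every cube $B$ of side $m$.
\end{definition}

The trivial bound is of order $m^{2D}$. Note that bounded growth is preserved, with the same $R$, when some of the $F_s$ are replaced by zero. Our first criterion says that $D$ independent multiplication operators are banded.

\begin{lemma}\label{lem:banded}
Let $g_1,\ldots,g_D$ be algebraically independent Laurent polynomials. Suppose there is an integer $w$ such that each $g_iF_s$ is a linear combination of the $F_{s'}$ with $\|s'-s\|_\infty\le w$. Then $(F_s)$ has bounded growth.
\end{lemma}

\begin{proof}
The field $\C(x_1,\ldots,x_D)$ is a finite extension of $\C(g_1,\ldots,g_D)$, since both have transcendence degree $D$. Let $\varepsilon_1=1,\varepsilon_2,\ldots,\varepsilon_J$ be a basis of the extension, and let $\mathcal Q_k$ be the space of polynomials of total degree at most $k$ in the $g_i$. Clearing denominators gives an integer $c$ and a non-zero $\delta\in\mathcal Q_c$ with $\delta x_i\varepsilon_j\in\sum_l\varepsilon_l\mathcal Q_c$ for all $i$ and $j$. Iterating, we get $\delta^{Dm}\Pi_m\subset\sum_l\varepsilon_l\mathcal Q_{cDm}$. Therefore
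$$
\dim(\Pi_mE_B)\le J\dim(\mathcal Q_{cDm}E_B)\le J(m+2wcDm)^D,
$$
where the second inequality uses the bandwidth $w$.
\end{proof}

\begin{proposition}\label{prop:GZ}
Let $G$ be a GZ group and $\Phi$ an Euler parametrisation. Put $F_s=\rho_{PQ}\circ\Phi$ if $s=(P,Q)$ is a pair of patterns, and $F_s=0$ for all other $s\in\Z^D$. Then $(F_s)$ has bounded growth.
\end{proposition}

\begin{proof}
The groups $H_k\times H_k$ act on $\A=\bigcup_b\A_b$ by left and right translation. Their isotypic projections generate the GZ algebra of this action, and the $\rho_{PQ}$ are a joint eigenbasis. That is, each isotypic component of $H_k\times H_k$ is spanned by the $\rho_{PQ}$ with one value of $(P_k,Q_k)$.

Fix $h\in\A_{b_0}$. Multiplication $\A_{b_0}\otimes\A\to\A$ is equivariant, and tensoring with $\A_{b_0}$ moves a highest weight of $H_k\times H_k$ by one of finitely many weights. Applying this for each $k$ shows that $h\rho_{PQ}$ is a combination of the $\rho_{P'Q'}$ with $(P',Q')$ at bounded distance from $(P,Q)$.

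Now take a point $x$ at which the differential of $\Phi$ is invertible. Since $G$ has a faithful representation, there are $h_1,\ldots,h_D\in\A$ whose differentials at $\Phi(x)$ are linearly independent. The Laurent polynomials $g_i=h_i\circ\Phi$ have non-zero Jacobian, so they are algebraically independent, and Lemma~\ref{lem:banded} applies.
\end{proof}

For a general group we use instead the commuting operators $X_j=z_j\,\partial/\partial z_j$ on formal series $\sum_sa_s(x)z^s$, whose joint spectrum is again a lattice. We write $[z^s]$ for extraction of a coefficient. The next proof adapts Bernstein's dimension count for holonomic modules \cite{Bernstein}. The point for us is that the bound does not depend on the eigenvalue.

\begin{proposition}\label{prop:rational}
Let $p$ and $q$ be polynomials in $z_1,\ldots,z_D$ whose coefficients are Laurent polynomials in $x_1,\ldots,x_D$, with $q(x,0)=1$. Then the coefficients $F_s=[z^s](p/q)$ have bounded growth.
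\end{proposition}

\begin{proof}
Consider nested spaces $\mathcal M_0\subset \mathcal M_1\subset\cdots$ of formal series $\sum_{s\in\Z^k}a_s(x)z^s$ in $k$ variables. We call them a \emph{filtration of type $(C,n)$} if $\dim \mathcal M_m\le C(m+1)^n$ and each of the operators $x_i$, $z_j$, $z_j^{-1}$ and $X_j$ maps $\mathcal M_m$ into $\mathcal M_{m+1}$.

We claim that in this situation, for every integer $\sigma$, the spaces $\mathcal M_m'=[z_k^\sigma]\mathcal M_m$ form a filtration of type $((2^n+3^n)C,\,n-1)$ in $k-1$ variables. The extraction commutes with the remaining operators, so only the dimension needs proof. Let $\mathcal K_j$ be the kernel of $X_k-\sigma$ on $\mathcal M_j$. The spaces $z_k^i\mathcal K_j$ for $0\le i\le m$ lie in $\mathcal M_{j+m}$ and belong to distinct eigenvalues of $X_k$. Hence
$$
(m+1)\dim \mathcal K_j\le\dim \mathcal M_{j+m}.
$$
The extraction annihilates the subspace $(X_k-\sigma)\mathcal M_j$ of $\mathcal M_{j+1}$, so for $j\ge m$ we have
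$$
\dim \mathcal M_m'\le\dim \mathcal M_{j+1}'\le\dim \mathcal M_{j+1}-\dim \mathcal M_j+\dim \mathcal K_j.
$$
Summing over $j=m,\ldots,2m$ gives $(m+1)\dim \mathcal M_m'\le\dim \mathcal M_{2m+1}+\dim \mathcal M_{3m}$, which proves the claim.

Let the integer $c\ge1$ bound the degrees of $p$ and $q$ in all $2D$ variables. Let $\mathcal M_m$ consist of the series $h/q^{m+1}$, where $h$ is a Laurent polynomial in $x$ and $z$ of degree at most $2c(m+1)$. The identities
$$
\frac h{q^{m+1}}=\frac{qh}{q^{m+2}},\qquad X_j\frac h{q^{m+1}}=\frac{qX_jh-(m+1)hX_jq}{q^{m+2}}
$$
show that this is a filtration of type $(C,2D)$ for some $C$, and $p/q\in \mathcal M_0$. Applying the claim $D$ times gives $\dim[z^s]\mathcal M_m\le C'(m+1)^D$, with $C'$ independent of $s$. Finally, for $\alpha,\delta\in\{0,\ldots,m\}^D$ we have
$$
x^\alpha F_{s+\delta}=[z^s]\bigl(x^\alpha z^{-\delta}p/q\bigr)\in[z^s]\mathcal M_{2Dm}.
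$$
So $\dim(\Pi_mE_B)\le C'(2Dm+1)^D$ for every cube $B$ of side $m$.
\end{proof}

\section{Summing a family of bounded growth}\label{sec:sum}

Bounded growth will play the part of a three-term recurrence. Call a list of functions $h_1,\ldots,h_k$ \emph{$t$-independent} if $\sum_ja_jh_j=0$ with $a_j\in\Pi_t$ forces every $a_j$ to vanish. The next lemma starts from a maximal independent list, as in Ruzsa's covering argument \cite{Ruzsa}. The additional work is to find one denominator that serves the whole space.

\begin{lemma}\label{lem:cover}
Let $m\ge1$, and let $E$ be a non-zero space of Laurent polynomials with $\dim(\Pi_mE)\le R(m+1)^D$. Then there exist an integer $t$ with $m\le t\le3^{R-1}m$, a $3t$-independent list $h_1,\ldots,h_k\in E$ with $k\le R$, a non-zero $q\in\Pi_t$, and linear maps $c_j:E\to\Pi_{2t}$ such that
\begin{equation}\label{eq:cover}
qf=\sum_{j=1}^kc_j(f)h_j\qquad\text{for all }f\in E.
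\end{equation}
\end{lemma}

\begin{proof}
Let $k(t)$ be the greatest length of a $t$-independent list in $E$. It is at least one and does not increase with $t$. Since $\dim\Pi_m=(m+1)^D$, we have $k(m)\le R$. Two consecutive terms of $k(m),k(3m),\ldots,k(3^Rm)$ must therefore agree, say $k(t)=k(3t)=k$. Choose a $3t$-independent list $h_1,\ldots,h_k$ in $E$.

For each $f\in E$ the list $f,h_1,\ldots,h_k$ is not $t$-independent, so we can choose a relation
$$
pf=\sum_ja_jh_j,\qquad p,a_1,\ldots,a_k\in\Pi_t,\quad p\ne0.
$$
Set $\phi(f)=(a_1/p,\ldots,a_k/p)$. We check that $\phi$ is linear. If $f''=\alpha f+\beta f'$, then the three chosen relations give
$$
\sum_j\bigl(pp'a_j''-\alpha p'p''a_j-\beta pp''a_j'\bigr)h_j=0.
$$
The coefficients lie in $\Pi_{3t}$ and hence vanish. This says that $\phi(f'')=\alpha\phi(f)+\beta\phi(f')$.

Let $q$ be the least common denominator of the finite-dimensional space $\phi(E)$. For each irreducible factor $\pi$ of $q$, the $f$ for which $(q/\pi)\phi(f)$ is polynomial form a proper subspace of $E$. Take $f$ outside these finitely many subspaces. Then $q$ is the least common denominator of the single vector $\phi(f)$. It divides the corresponding $p$, and so $q\in\Pi_t$.

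For arbitrary $f\in E$ we now put $c_j(f)=q\phi_j(f)=qa_j/p$. This is a polynomial by the choice of $q$, and its degree in each variable is at most $2t$.
\end{proof}

\begin{theorem}\label{thm:sum}
Let $(F_s)$ have bounded growth. Let $S$ be a subset of a cube of side $\Ord(b)$, and suppose that $F_s$ has degree $\Ord(b)$ for $s\in S$. Then the monomial coefficients of $f=\sum_{s\in S}v_sF_s$ can be computed from the numbers $v_s$ in $\Ord(b^D\log^2b)$ operations.
\end{theorem}

\begin{proof}
Replace $F_s$ by zero for $s\notin S$, and enlarge the cube so that its side is a power of $3^R$. Build a tree by cutting each cube of side $m>1$ into $3^{RD}$ children of side $m/3^R$. Discard the cubes with $E_B=0$, and fix the data of Lemma~\ref{lem:cover} for $E_B$ at each remaining cube. Working upwards from the leaves, we compute the polynomials $c_j(f_B)$ attached to $B$, where $f_B=\sum_{s\in B\cap S}v_sF_s$. At a leaf they are $v_sc_j(F_s)$, which costs $\Ord(1)$ operations.

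Let $B$ have side $m>1$, and use primes for the data of a child $B'$. Multiply the relation $q'f_{B'}=\sum_jc_j'(f_{B'})h_j'$ by $q$. Both $f_{B'}$ and the $h_j'$ lie in $E_B$, so \eqref{eq:cover} gives
$$
\sum_l\Bigl(q'c_l(f_{B'})-\sum_jc_j'(f_{B'})c_l(h_j')\Bigr)h_l=0.
$$
The branching factor was chosen so that $t'\le3^{R-1}m/3^R\le t/3$. The coefficients in this relation therefore lie in $\Pi_{2t'+2t}\subset\Pi_{3t}$, and they vanish. Summing over the children, we obtain
\begin{equation}\label{eq:merge}
c_l(f_B)=\sum_{B'}\sum_j\frac{c_l(h_j')}{q'}\,c_j'(f_{B'}).
\end{equation}
This sum has $\Ord(1)$ terms, and the rational functions $c_l(h_j')/q'$ do not depend on the input.

The left side of \eqref{eq:merge} lies in $\Pi_{2t}$. Take a product grid of roots of unity whose order is the least power of two exceeding $2t$. Rotate it by an element of $\T^D$ so that no $q'$ vanishes on it; almost every rotation will do. We evaluate the $c_j'(f_{B'})$ on this grid by FFTs, form \eqref{eq:merge} pointwise using precomputed constants, and interpolate by inverse FFTs. As $t=\Ord(m)$, this costs $\Ord(m^D\log m)$ operations. There are $\Ord((b/m)^D)$ cubes of side $m$ and $\Ord(\log b)$ levels, so the total is $\Ord(b^D\log^2b)$.

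At the root we have $f=\sum_jc_j(f)\,h_j/q$, where $f$ and the $c_j(f)$ have degree $\Ord(b)$. One more evaluation and interpolation, on a rotated grid of $\Ord(b^D)$ points avoiding the zeros of $q$, yields the coefficients of $f$.
\end{proof}

For a GZ group, the pairs of patterns that occur in $\A_b$ have entries of size $\Ord(b)$. Combining the theorem with Propositions~\ref{prop:reduce} and~\ref{prop:GZ} gives our first result.

\begin{corollary}\label{cor:GZ}
For $U(n)$, $SU(n)$, $SO(n)$ and $\mathrm{Spin}(n)$, with $n$ fixed, Problems~\ref{prob:synth} and~\ref{prob:anal} can be solved in the orthonormal Gelfand--Tsetlin bases in $\Ord(d\log^2d)$ operations.
\end{corollary}

\section{Handling an arbitrary compact Lie group}\label{sec:general}

Let $G$ be connected for the moment, and use the bases of Definition~\ref{def:standard}. We do not know that the entries of $\rho_\lambda$ have bounded growth. We work instead with the matrices
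$$
F_\lambda(g)_{ac}=[y^c]\,u_{\lambda,a}(gN(y)),\qquad (L_\lambda)_{ac}=[y^c]\,\tilde u_{\lambda,a}(y),\qquad a,c\in S_\lambda.
$$
In the lexicographic order $L_\lambda$ is lower triangular with unit diagonal, and \eqref{eq:rho} gives
\begin{equation}\label{eq:FL}
F_\lambda(g)=\rho_\lambda(g)L_\lambda.
\end{equation}
For the adjoint representation of $SU(3)$, the $8\times8$ matrix $L_\lambda$ has a single non-zero entry off the diagonal. It comes from $\tilde u_2\tilde u_5=y_1y_2+y_2y_3$, whose second term is the leading term of $\tilde u_3\tilde u_4$.

\begin{lemma}\label{lem:F}
For any Euler parametrisation $\Phi$, the coefficients of $\sum_{\|\lambda\|\le b}\tr\bigl(C_\lambda F_\lambda(\Phi(x))\bigr)$ can be computed from the matrices $C_\lambda$ in $\Ord(b^D\log^2b)$ operations.
\end{lemma}

\begin{proof}
To a piece $e^0+\N^I$ of Lemma~\ref{lem:pieces} we attach the series
\begin{equation}\label{eq:series}
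\sum_{e\in\N^I}z^e\,u^{e^0+e}(\Phi(x)N(y))=\frac{u^{e^0}(\Phi(x)N(y))}{\prod_{j\in I}\bigl(1-z_ju_j(\Phi(x)N(y))\bigr)}.
\end{equation}
Each $u_j(\Phi(x)N(y))$ is a polynomial in $y$ and a Laurent polynomial in $x$. The variables $(z,y)$ number $|I|+\nu\le r+2\nu=D$, and we add unused variables to reach exactly $D$. By Proposition~\ref{prop:rational}, the coefficients of \eqref{eq:series} with respect to $(z,y)$ have bounded growth.

If $e(\lambda,a)=e^0+e$, then $F_\lambda(\Phi(x))_{ac}$ is the coefficient of $z^ey^c$. When $\|\lambda\|\le b$, its index $(e,c)$ and its degree in $x$ are both $\Ord(b)$. We apply Theorem~\ref{thm:sum} to each of the finitely many pieces and add the results.
\end{proof}

It remains to apply $L_\lambda^{-1}$. Back substitution here is the subduction algorithm for subalgebras (see \cite{Kaveh}), and has quadratic cost. We accelerate it using the following lemma.

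\begin{lemma}\label{lem:monomials}
Fix polynomials $\tau_1,\ldots,\tau_J$ in $k$ variables, the first of which is called $\eta$, and fix a constant $C$. Let $w\le\beta$ be powers of two with $\beta\ge2$, and let $S$ be a subset of a $w\times\beta\times\cdots\times\beta$ box in $\Z^k$. Suppose that $e:S\to\N^J$ satisfies $\|e(a)\|\le C\beta$ and $\|e(a)-e(a')\|\le C\|a-a'\|$. Then $\sum_{a\in S}v_a\tau^{e(a)}\bmod\eta^w$ can be computed from the $v_a$ in $\Ord(w\beta^{k-1}\log^2\beta)$ operations.
\end{lemma}

\begin{proof}
For $m=1,2,4,\ldots,\beta$, cut the box into cells of shape $\min(w,m)\times m\times\cdots\times m$. For a cell $B$ that meets $S$, let $e_B$ be the entrywise minimum of $e$ on $B\cap S$, and put
$$
Z_B=\sum_{a\in B\cap S}v_a\tau^{e(a)-e_B}\bmod\eta^w.
$$
For $m=1$ this is an input. For $m>1$ we have $Z_B=\sum_{B'}\tau^{e_{B'}-e_B}Z_{B'}\bmod\eta^w$, summed over the at most $2^k$ cells $B'\subset B$ of the previous level that meet $S$.

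All the exponents that appear are non-negative and of size $\Ord(m)$. After reduction modulo $\eta^w$, each polynomial is therefore supported in a box with $\Ord(|B|)$ points. The multipliers are precomputed, so FFT multiplication gives $Z_B$ in $\Ord(|B|\log\beta)$ operations. Each of the $\Ord(\log\beta)$ levels thus costs $\Ord(w\beta^{k-1}\log\beta)$. When $B$ is the whole box we finish by multiplying by $\tau^{e_B}\bmod\eta^w$. This has degree $\Ord(\beta)$, so the last step costs no more than one level.
\end{proof}

\begin{lemma}\label{lem:solve}
For $\|\lambda\|\le b$, the matrix $L_\lambda^{-1}$ can be applied to a row or column vector in $\Ord(b^\nu\log^3b)$ operations.
\end{lemma}

\begin{proof}
We may assume $\nu\ge1$, and by transposition it is enough to treat row vectors. Choose a power of two $\beta=\Ord(b)$, at least $2$, with $S_\lambda\subset\{0,\ldots,\beta-1\}^\nu$. A \emph{slab} $\Sigma$ is a subset of this cube obtained by fixing $a_1,\ldots,a_{i-1}$, confining $a_i$ to a dyadic interval of some length $w$, and leaving the later entries free. Thus $|\Sigma|=w\beta^{\nu-i}$. Let $L_\Sigma$ be the principal submatrix of $L_\lambda$ on $\Sigma\cap S_\lambda$.

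We first show that $v\mapsto vL_\Sigma$ costs $\Ord(|\Sigma|\log^2\beta)$ operations. Regard $\tilde u_j$ as a polynomial in $y_1,\ldots,y_{i-1}$, and take its lexicographically leading coefficient, which is a polynomial in $y_i,\ldots,y_\nu$. Its degree in $y_i$ is the $i$th entry of the leading exponent of $u_j$. Dividing by that power of $y_i$ leaves a polynomial $\tau_j$ in $\eta=1/y_i$ and $y_{i+1},\ldots,y_\nu$. Leading coefficients are multiplicative, so
$$
[y_1^{a_1}\cdots y_{i-1}^{a_{i-1}}]\,\tilde u_{\lambda,a}=y_i^{a_i}\tau^{e(\lambda,a)}.
$$
Let $\bar a$ be the largest value of $a_i$ on $\Sigma$. All points of $\Sigma$ share their first $i-1$ entries. Hence, for $c\in\Sigma\cap S_\lambda$,
$$
(vL_\Sigma)_c=\bigl[\eta^{\bar a-c_i}y_{i+1}^{c_{i+1}}\cdots y_\nu^{c_\nu}\bigr]\sum_{a\in\Sigma\cap S_\lambda}v_a\,\eta^{\bar a-a_i}\tau^{e(\lambda,a)}.
$$
Since $0\le\bar a-c_i<w$, we need the sum only modulo $\eta^w$. Split it according to the piece containing $e(\lambda,a)$. By Lemma~\ref{lem:pieces}, each part satisfies the hypotheses of Lemma~\ref{lem:monomials} for the polynomials $\eta,\tau_1,\ldots,\tau_K$. This gives the stated cost.

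Now we solve $vL_\Sigma=\xi$ recursively. A slab with more than one point can be halved in its first non-constant coordinate, giving slabs $\Sigma_-$ and $\Sigma_+$ with every point of $\Sigma_-$ preceding every point of $\Sigma_+$. Solve $v_+L_{\Sigma_+}=\xi_+$ first. Then compute $(0,v_+)L_\Sigma$, subtract its $\Sigma_-$ part from $\xi_-$, and solve the resulting system on $\Sigma_-$. Starting from the whole cube, the recursion has $\nu\log_2\beta$ levels. The slabs at each level partition the cube, so each level costs $\Ord(\beta^\nu\log^2\beta)$.
\end{proof}

If $G$ is disconnected, we choose the basis of each irreducible representation so that its restriction to $G_0$ is block diagonal, with blocks $\rho_\lambda$ as in Definition~\ref{def:standard}. The same block may occur several times. As in \cite{Olver}, Schur's lemma controls the maps between the copies.

\begin{theorem}\label{thm:main}
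For every compact Lie group $G$, Problems~\ref{prob:synth} and~\ref{prob:anal} can be solved in these bases in $\Ord(d\log^3d)$ operations.
\end{theorem}

\begin{proof}
We verify the hypothesis of Proposition~\ref{prop:reduce}. Suppose first that $G$ is connected. By \eqref{eq:FL},
$$
\tr\bigl(C_\lambda\rho_\lambda(g)\bigr)=\tr\bigl((L_\lambda^{-1}C_\lambda)F_\lambda(g)\bigr).
$$
There are $\Ord(b^r)$ weights $\lambda$, and each $C_\lambda$ has $\Ord(b^\nu)$ columns. By Lemma~\ref{lem:solve}, all the products $L_\lambda^{-1}C_\lambda$ can be formed in $\Ord(b^{r+2\nu}\log^3b)=\Ord(d\log^3d)$ operations. Lemma~\ref{lem:F} completes this case.

In general, write $\Phi(x)=\Phi_0(x)\gamma$, where $\Phi_0$ is an Euler parametrisation of $G_0$ and conjugation by $\gamma$ preserves the maximal torus and the positive roots. This is possible because $G_0$ acts transitively on pairs consisting of a maximal torus and a positive system. Then
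$$
\tr\bigl(C_\rho\,\rho(\Phi(x))\bigr)=\tr\bigl(\rho(\gamma)C_\rho\,\rho(\Phi_0(x))\bigr).
$$
By Frobenius reciprocity, each $\rho$ has at most $[G:G_0]$ blocks, and each $\rho_\lambda$ occurs in at most $[G:G_0]$ of the $\rho$. Once we have the matrices $\rho(\gamma)C_\rho$, we can add up the diagonal blocks belonging to each $\lambda$ and use the connected case. It therefore suffices to apply $\rho(\gamma)$ to a vector in $\Ord(b^\nu\log^3b)$ operations.

Let $\mu$ be the image of $\lambda$ under $\gamma$. The function $h\mapsto u_{\mu,a}(\gamma h\gamma^{-1})$ lies in $\RR_\lambda$, so we may write it as $\sum_c(J_\lambda)_{ac}u_{\lambda,c}(h)$. The matrix $J_\lambda$ is non-zero, and \eqref{eq:rho} gives $J_\lambda\rho_\lambda(g)=\rho_\mu(\gamma g\gamma^{-1})J_\lambda$. By Schur's lemma, every non-zero block of $\rho(\gamma)$ is a scalar multiple of some $J_\lambda$. Put $\tau_j(y)=u_j(\gamma N(y)\gamma^{-1})$. For a row vector $v$ we have
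$$
(vJ_\lambda L_\lambda)_c=[y^c]\sum_{a\in S_\mu}v_a\tau^{e(\mu,a)}.
$$
Apply Lemma~\ref{lem:monomials} to each piece, with $\eta=y_1$ and with $w=\beta=\Ord(b)$ exceeding all entries of $S_\lambda$ and $S_\mu$. This computes $vJ_\lambda L_\lambda$, and Lemma~\ref{lem:solve} then gives $vJ_\lambda$. (If $\nu=0$, then $J_\lambda$ is a scalar.) Transposition handles column vectors.
\end{proof}

\section{Algorithms}\label{sec:alg}

Algorithm~\ref{alg:sum} is the procedure of Theorem~\ref{thm:sum}. For a GZ group, one call to it followed by an FFT solves Problem~\ref{prob:synth}. Algorithm~\ref{alg:synth} treats a general group. In both cases Problem~\ref{prob:anal} is solved by multiplying the samples by the weights $w_g$ and running the transposed algorithm for $x\mapsto\Phi(x)^{-1}$.

\begin{algorithm}[ht]
\caption{Sum a family of bounded growth}\label{alg:sum}
\noindent\textbf{Input:} Numbers $v_s$ for $s\in S$.

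\noindent\textbf{Output:} The monomial coefficients of $f=\sum_sv_sF_s$.
\begin{algorithmic}[1]
\State At each leaf $B=\{s\}$, set $c_j(f_B)=v_sc_j(F_s)$.
\For{each larger cube $B$, in order of increasing side}
\State Evaluate the polynomials of the children of $B$ on the rotated grid of $B$.
\State Combine the values by \eqref{eq:merge}, and interpolate to obtain the $c_l(f_B)$.
\EndFor
\State At the root, evaluate $\sum_jc_j(f)h_j/q$ on a rotated grid and interpolate.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Evaluate a Fourier series on a compact Lie group (Problem~\ref{prob:synth})}\label{alg:synth}
\noindent\textbf{Input:} Matrices $\hat f(\rho)$ for $\rho\in\widehat G_b$.

\noindent\textbf{Output:} The values of $f$ on $\GG_b$.
\begin{algorithmic}[1]
\For{each component of $G$, with parametrisation $\Phi_0(x)\gamma$}
\State Let $C_\lambda$ be the sum of the diagonal blocks of type $\lambda$ in all the $d_\rho\,\rho(\gamma)\hat f(\rho)$.
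\State Replace $C_\lambda$ by $L_\lambda^{-1}C_\lambda$ using Lemma~\ref{lem:solve}.
\State For each piece, run Algorithm~\ref{alg:sum} on the coefficients of \eqref{eq:series} for $\Phi_0$, with input $(C_\lambda)_{ca}$ at the index $(e(\lambda,a)-e^0,c)$.
\State Add the results and evaluate at the $M$th roots of unity by an FFT.
\EndFor
\end{algorithmic}
\end{algorithm}

The constants in Algorithm~\ref{alg:sum} can be found by linear algebra once the $F_s$ are known. In Lemma~\ref{lem:cover}, $t$-independence is a Zariski-open condition, so a generic list attains $k(t)$. The polynomial $p$ in a relation for a generic $f$ is a multiple of $q$ lying in $\Pi_t$, and can be used in its place. The polynomials $c_j(f)$ are then the unique solution of the linear system \eqref{eq:cover}. All these systems have $\Ord(d)$ equations and unknowns. With random choices that succeed with probability one, the precomputation therefore takes polynomially many arithmetic operations in $d$. It is done once for each $b$ and is not included in our bounds.

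\section{Examples}\label{sec:examples}

For $SO(3)$, Corollary~\ref{cor:GZ} recovers the known bound $\Ord(b^3\log^2b)$. It gives $\Ord(b^8\log^2b)$ for $SU(3)$ and $\Ord(b^{10}\log^2b)$ for $SO(5)$. Theorem~\ref{thm:main} gives $\Ord(b^{14}\log^3b)$ for $G_2$ and $\Ord(b^{n(2n+1)}\log^3b)$ for $Sp(n)$.

Some consequences do not involve a choice of basis. An operator on $\A_b$ that commutes with left and right translations multiplies each $\hat f(\rho)$ by a scalar. Examples are the projection onto any set of isotypic components, convolution with a class function, and the solution operators of the heat and Schr\"odinger equations for a bi-invariant metric. On every compact Lie group, each such operator can be applied to the samples of $f$ in $\Ord(d\log^3d)$ operations.

Our last example concerns orthogonal polynomials. Take a reduced root system of rank $D$, and identify its weight lattice with $\Z^D$ using the fundamental weights $\omega_i$. For a dominant weight $\lambda$, let $m_\lambda$ be the sum of $x^\mu$ over the Weyl orbit of $\lambda$. Write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of positive roots. Consider a family
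$$
p_\lambda=m_\lambda+\sum_{\mu<\lambda}c_{\lambda\mu}m_\mu
$$
that is orthogonal with respect to an integrable, almost everywhere positive weight on $\T^D$. This includes the Macdonald polynomials with $0<q,t<1$ and the Heckman--Opdam Jacobi polynomials with non-negative multiplicities \cite{Macdonald}.

\begin{corollary}
An expansion $\sum_{\|\lambda\|\le b}v_\lambda p_\lambda$ can be converted to monomials, and back, in $\Ord(b^D\log^2b)$ operations.
\end{corollary}

\begin{proof}
The orbit sums $g_i=m_{\omega_i}$ are algebraically independent, and $g_ip_\lambda$ involves only those $p_\mu$ with $\mu\le\lambda+\omega_i$. On $\T^D$ the complex conjugate of $g_i$ is some $g_{i^*}$. If $p_\mu$ occurs in $g_ip_\lambda$, then by orthogonality $p_\lambda$ occurs in $g_{i^*}p_\mu$, so $\lambda\le\mu+\omega_{i^*}$. Thus $-\omega_{i^*}\le\mu-\lambda\le\omega_i$, which leaves finitely many values of $\mu-\lambda$. Lemma~\ref{lem:banded} and Theorem~\ref{thm:sum} give the conversion to monomials.

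In the other direction, the coefficients of $f$ are $v_\lambda=\langle f,p_\lambda\rangle/\langle p_\lambda,p_\lambda\rangle$. The products $f\bar p_\lambda$ have degree $\Ord(b)$, so the inner products are weighted sums over a grid of $\Ord(b^D)$ roots of unity. They are computed by the conjugate transpose of the map that evaluates an expansion on that grid.
\end{proof}

\section{Future work}\label{sec:future}

Our results determine the arithmetic complexity up to logarithmic factors, but we have not implemented the algorithms, and as they stand they are unlikely to be practical. The pigeonhole step in Lemma~\ref{lem:cover} costs a factor that is exponential in $R$. For a particular group such as $SU(3)$, explicit generators for each cube might give far smaller constants. The divisions in \eqref{eq:merge} may also amplify rounding errors. It would be valuable to have a stable version, perhaps in the form of a butterfly factorisation based on the same cubes.

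For the symplectic and exceptional groups we do not know whether quasi-linear complexity can always be achieved in orthonormal bases, or whether the third logarithm can be removed. That logarithm comes only from Lemma~\ref{lem:solve}. Homogeneous spaces are another natural target: Theorem~\ref{thm:sum} suggests looking for a labelling of the harmonics by a lattice whose rank equals the dimension of the space.

Finally, the method relies on the dimension being fixed while the band limit grows. It does not address the corresponding question for finite groups, where the best general bound known to us is $\Ord(|G|^{\omega/2+\epsilon})$, with $\omega$ the exponent of matrix multiplication \cite{Umans}.

\end{document}
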